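\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{lemA}{Lemma A}
\newtheorem*{lemB}{Lemma B}
\newtheorem*{lemC}{Lemma C}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\Pl}{\mathcal{P}}
\newcommand{\Cl}{\mathcal{S}}
\newcommand{\Sch}{\mathfrak{S}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}

\begin{document}
\title[Self-shrinkers of high genus: Uniqueness]{Mean curvature self-shrinkers of high genus: Uniqueness and sharp asymptotics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every large $g$ we prove that there is, up to reflection, exactly one properly embedded self-shrinker in $\R^3$ of genus $g$ with the $4g+4$ symmetries of the Kapouleas--Kleene--M\o ller surface. Nothing is assumed about its entropy or its ends. In particular, the min-max shrinkers of Buzano--Nguyen--Schulz coincide with the desingularized ones in high genus.

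We also find the asymptotic cone to leading order. Its slope is $2\Gamma(g/2)/(\sqrt e\,(g+1)!)$, and this gives the exact order of convergence to the union of the plane and the sphere.

The key step is a balancing formula for the bent Scherk tower. Its sign is incompatible with an integral identity for cylindrical wings, which rules out the competing desingularization of a plane and a cylinder.
\end{abstract}
\maketitle

\section{Introduction}

Self-shrinkers are the models for singularities of mean curvature flow. The first non-compact embedded examples of positive genus were constructed by Kapouleas, Kleene and M\o ller \cite{KKM}, and independently by Nguyen \cite{Ng}, by desingularizing the union of a plane $\Pl$ and the sphere $\Sp(2)$ of radius $2$. For every large $g$, the main theorem of \cite{KKM} provides a self-shrinker of genus $g$ with $4g+4$ symmetries and one end. The end is asymptotic to a non-flat cone, and in the ball $B_R$ the surface lies within $CR/g$ of $\Pl\cup\Sp(2)$.

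Buzano, Nguyen and Schulz \cite{BNS} later produced by min-max a self-shrinker $\Theta_g$ of every genus $g$, containing $g+1$ equiangular lines. They proved that it has one end when $g$ is large. They left open whether it is then the surface of \cite{KKM}, and whether it has all $4g+4$ symmetries. A third construction, by mean curvature flow, is due to Hoffman, Mart\'in and White \cite{HMW}.

We strengthen the theorem of \cite{KKM} from existence to existence and uniqueness, and replace its estimates by sharp ones. In this paper a self-shrinker is always smooth, properly embedded and without boundary. In cylindrical coordinates $(r,\theta,z)$, let $\Pl=\{z=0\}$ and
\[
L_n=\{z=0,\ \sin n\theta=0\},
\]
a union of $n$ lines. Let $G_n$ be the group of order $4n$ generated by
\[
\rho:(\theta,z)\mapsto(-\theta,-z),\qquad \omega:(\theta,z)\mapsto(\theta+\pi/n,-z).
\]
After a rotation of coordinates, $G_{g+1}$ is the group used in \cite{KKM}. Finally, put
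\[
\sigma_g=\frac{2\,\Gamma(g/2)}{\sqrt e\,(g+1)!},\qquad\text{so that}\quad \log\sigma_g=-\tfrac g2\log g+O(g).
\]

\begin{theorem}\label{main}
The following hold for every large enough integer $g$.
\begin{itemize}
\item[(i)] Up to reflection in $\Pl$, there is exactly one self-shrinker $\Sigma_g$ of genus $g$ that is invariant under $G_{g+1}$.
\item[(ii)] Up to the same reflection, $\Sigma_g$ is the only non-flat self-shrinker of genus at most $g$ that contains $L_{g+1}$.
\item[(iii)] Outside $B_3$, $\Sigma_g$ is a graph over $\Pl$. For one of the two mirror images, it is asymptotic to the cone $z=r\,\varsigma_g(\theta)$, where, uniformly in $\theta$ as $g\to\infty$,
\[
\varsigma_g(\theta)=(1+o(1))\,\sigma_g\sin\big((g+1)\theta\big).
\]
\item[(iv)] With absolute constants $c,C>0$, and for all $R\ge3$,
\[
c\Big(\frac1g+\sigma_gR\Big)\le d_H\big[\Sigma_g\cap B_R,\ (\Pl\cup\Sp(2))\cap B_R\big]\le C\Big(\frac1g+\sigma_gR\Big).
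\]
\item[(v)] The entropy of $\Sigma_g$ is $\displaystyle 1+\frac4e-\frac{4\log2}{e\,g}+o(1/g)$.
\end{itemize}
\end{theorem}

The existence of $\Sigma_g$ is taken from \cite{KKM}. Since $\Theta_g$ satisfies the hypotheses of (ii), we can answer both questions from \cite{BNS} in high genus.

\begin{corollary}
For large $g$, the min-max self-shrinker $\Theta_g$ is congruent to the Kapouleas--Kleene--M\o ller self-shrinker. In particular, it has all $4g+4$ symmetries.
\end{corollary}

The main obstacle to (i) and (ii) is a second candidate with the same genus and symmetries, namely a desingularization of a plane and a cylinder. Angenent proposed such a surface as a possible counterexample to Ilmanen's conjecture on cylindrical ends; see the footnote to that conjecture in \cite{Il}. It is balanced to leading order, and no topological argument excludes it. In \cite{BNS} it is avoided by means of an area bound for the particular sweepout used there. We show that, with this genus and symmetry, it does not exist for large $g$, whatever its behavior far from the origin.

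Characterizations by genus and symmetry are known for the Costa--Hoffman--Meeks surfaces \cite{HM} and for the Lawson surfaces \cite{KW}. The methods here are different, but several ingredients are borrowed. The Riemann--Hurwitz count and the capping construction in Section 5 follow \cite{BNS}, and the area bound uses the method of Hersch and Yang--Yau \cite{YY}. The role of balancing and of the translational kernel on Scherk's surface comes from \cite{Ka} and \cite{KKM}, and the description of that kernel from \cite{MR}. A term in $\log 2$ like the one in (v) occurs in the area of the Lawson surfaces \cite{HHT}.

Our threshold for $g$ comes from compactness and is not explicit. One expects a one-ended example for \emph{every} $g\ge1$, as conjectured in \cite{Il} and \cite{BNS}. We do not prove this, and small genus remains open.

\section{Overview of the paper}

Put $n=g+1$, and consider any sequence of self-shrinkers as in (ii), with $n\to\infty$. The symmetry forces the surfaces to be hyperelliptic, which bounds their entropy. It also forces all the genus to collect along one circle, of radius $R_*$ say. The limit is then the union of $\Pl$ with the sphere ($R_*=2$) or with the cylinder ($R_*=\sqrt2$), and near the circle the surfaces look like Scherk's tower.

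The tower has less area than its two asymptotic planes. As a result, its upper wing must lean away from the vertical, by the angle
\[
\beta=-\frac{(4-R_*^2)\log2}{2n}+o(1/n).
\]
For the cylinder this is an inward tilt of order $1/n$, and we show that no nearly cylindrical wing can lean inward by that much. For the sphere the leading term vanishes, which locates the tower to within $o(1/n)$. This is accurate enough to write any two solutions as graphs over one another, and a linear argument shows that they agree.

The paper is organized as follows. Sections 3 and 4 fix notation and record the equations and the quoted results. Section 5 treats the topology and the entropy bound, and Section 6 identifies the two possible limits. Section 7 describes the tower and its wings. Section 8 proves the balancing formula and excludes the cylinder. Section 9 treats the end, and Section 10 proves uniqueness. Three computations are placed in appendices.

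\section{Notation and conventions}

A point of $\R^3$ is denoted by $X$, and $\vp\in[-\pi/2,\pi/2]$ is its latitude. We write $\nu$ for a unit normal, $\nu_z$ for its vertical component, $A$ for the second fundamental form, and $\mu$ for the outward conormal along a boundary. The Gaussian weight and the Gaussian area are
\[
w=e^{-|X|^2/4},\qquad F(\Sigma)=\frac1{4\pi}\int_\Sigma w .
\]
The \emph{axis} is the $z$-axis, and $\Z_n$ is the group of rotations about it generated by $\omega^2$.

Let $\Cl_n$ be the set of non-flat self-shrinkers of genus at most $n-1$ that contain $L_n$. By Schwarz reflection, they are invariant under the half-turns about the lines of $L_n$, hence under $\rho$ and $\Z_n$. We always assume $n\ge5$. From Section 6 through Section 9, $\Sigma_n$ denotes a member of $\Cl_n$, so that the subscript is $n$ and not the genus.

Scherk's tower is
\[
\Sch=\{(\xi,\eta,t):\ \sinh\xi\,\sinh\eta=\sin t\}.
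\]
Positive constants $c,C$ are independent of $n$ and may change from line to line.

\section{The self-shrinker equation}

A self-shrinker satisfies $H=\frac12X\cdot\nu$. Equivalently, it is minimal for the metric $w\,\delta_{ij}$. Let $\Delta_w=\Delta-\frac12X\cdot\nabla$. The identity $\Delta_wX=-X/2$ gives
\begin{gather}
\Delta_w|X|^2=4-|X|^2,\label{dil}\\
(\Delta_w+1)(r^2-2)=2\nu_z^2,\qquad(\Delta_w+1)(z^2-2)=-2\nu_z^2.\label{quad}
\end{gather}
We also have \cite{CM}
\begin{equation}\label{nuz}
\Delta_w\nu_z+|A|^2\nu_z=0 .
\end{equation}

For a graph $z=h(x,y)$, the equation is
\begin{equation}\label{vert}
\mathcal Q(h):=a^{ij}(\nabla h)\,h_{ij}-\tfrac12X\cdot\nabla h+\tfrac12h=0,\qquad a^{ij}(p)=\delta_{ij}-\frac{p_ip_j}{1+|p|^2}.
\end{equation}
For a radial graph $\log|X|=u(\vp,\theta)$ over the unit sphere, it is
\begin{equation}\label{rad}
\mathcal R(u):=\Delta u-\frac{\nabla^2u(\nabla u,\nabla u)}{1+|\nabla u|^2}+\tfrac12e^{2u}-2=0 .
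\end{equation}
The linearization of $\mathcal R$ at $u=\log2$ is $\Delta+4$.

\begin{lemma}\label{neu}
If $v=v(\vp)$ solves $\Delta v+4v=0$ on the closed upper unit hemisphere and $v'(0)=0$, then $v=0$.
\end{lemma}
\begin{proof}
The even extension solves the equation on the whole sphere, and $4$ is not of the form $k(k+1)$.
\end{proof}

We will use the following known results.
\begin{itemize}
\item[(A)] \cite{DX}, \cite{CM}. A self-shrinker has finite Gaussian area, and this equals its entropy. Hence its area in any ball of radius $a$ is at most $CF(\Sigma)a^2$.
\item[(B)] \cite{BT}. On a self-shrinker, $\int f^2w\le4\int|\nabla f|^2w$ for all $f$ in the weighted space $H^1$ with $\int fw=0$. In particular, self-shrinkers are connected.
\item[(C)] \cite{Br}. A self-shrinker of genus zero is a plane through the origin, the sphere $\Sp(2)$, or a cylinder of radius $\sqrt2$ about a line through the origin.
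\item[(D)] \cite{Wh2}. In an open subset of a Riemannian $3$-manifold, properly embedded minimal surfaces with locally bounded area and genus subconverge to a smooth properly embedded minimal surface, possibly with multiplicity. The convergence is smooth away from a discrete set.
\item[(E)] \cite{Wh1}. There is $\ep_0>0$ such that a smooth mean curvature flow with Gaussian density ratios below $1+\ep_0$ satisfies uniform local curvature estimates. In particular, a non-flat self-shrinker has $F\ge1+\ep_0$.
\item[(F)] \cite{MW}. A connected properly immersed minimal surface in $\R^3$, with infinite symmetry group and density at infinity less than $3$, is a plane, a catenoid or a singly periodic Scherk surface.
\item[(G)] \cite{Os}. A complete non-flat orientable minimal surface in $\R^3$ has $\int|A|^2\ge8\pi$, with equality only for the catenoid and Enneper's surface.
\end{itemize}

\section{Topology and Gaussian area}

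Let $\Sigma$ be a $\Z_n$-invariant self-shrinker of genus at most $n-1$. The group $\Z_n$ preserves the two sides of $\Sigma$: it fixes either the side containing the origin, or the (necessarily vertical) normal at the origin. So it preserves orientation.

\begin{lemma}\label{RH}
Let $Q\subset\Sigma$ be a compact connected $\Z_n$-invariant subsurface. Assume that each boundary circle either lies on a sphere about the origin and misses the axis, or is a small graph over a horizontal circle centered on the axis. Let $M$ be the closed surface obtained by coning off the boundary circles. Then $\Z_n$ acts on $M$ freely away from $k$ fixed points, and one of the following holds:
\begin{itemize}
\item[(1)] $k=0$ and $M$ is a torus;
\item[(2)] $k=2$ and $M$ is a sphere;
\item[(3)] $k=4$, $M$ has genus $n-1$, and $M/\Z_n$ is a sphere over which the local monodromies are $1,1,-1,-1$.
\end{itemize}
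\end{lemma}
\begin{proof}
Suppose that a circle on a sphere is invariant under a non-trivial element of $\Z_n$. Then it separates the poles. Its rotated images enclose the same area, so they meet it and hence equal it. Thus every boundary circle has trivial stabilizer or is $\Z_n$-invariant. In the second case the generator acts on it with rotation number $\pm1/n$. At points of the axis the tangent plane is horizontal. So all local monodromies are $\pm1$.

Their sum vanishes modulo $n\ge5$. Hence $k\neq1,3$, and if $k=4$ each sign occurs twice. If $\gamma'$ is the genus of the quotient, the Riemann--Hurwitz formula shows that $M$ has genus $n\gamma'+\frac12(n-1)(k-2)$. This is at most $n-1$, which leaves only the listed cases.
\end{proof}

If $\Sigma\in\Cl_n$, then $\Sigma$ has positive genus by (C). Take for $Q$ the component of $\Sigma\cap \overline{B_R}$ through the origin, with $R$ large and generic. Then $k\ge1$, so we are in case (3), and $\Sigma$ has genus exactly $n-1$.

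\begin{lemma}\label{sym}
A $G_n$-invariant self-shrinker $\Sigma$ of genus $n-1$ belongs to $\Cl_n$.
\end{lemma}
\begin{proof}
If $0\in\Sigma$, the half-turns in $G_n$ about the lines of $L_n$ reverse the normal at $0$. They therefore exchange the sides of $\Sigma$, and so their axes lie in $\Sigma$.

Suppose that $0\notin\Sigma$, so that $G_n$ preserves each side. Let $Q$ be the component of $\Sigma\cap\overline{B_R}$ of genus $n-1$, with $R$ large and generic. No boundary circle of $Q$ bisects the area of $\partial B_R$. Indeed, such a circle would meet its image under $\omega$ and hence equal it. Then $\omega$ would preserve the discs it bounds, although $\omega$ has no fixed point on $\partial B_R$.

For each boundary circle let $D$ be the smaller of its two discs. Extend the circle radially out to radius $R+\operatorname{area}(D)$, and close it there with the dilate of $D$. The discs $D$ are nested or disjoint, so this embeds $M$ in $\R^3$ invariantly. By Lemma \ref{RH}, $M$ crosses the axis four times, and so it crosses each half-axis twice. Hence $0$ lies outside $M$.

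On the other hand, the map $(x+iy,z)\mapsto((x+iy)^n,z)$ identifies $\R^3/\Z_n$ with $\R^3$ and turns $\omega$ into $-\mathrm{Id}$. The embedded sphere $M/\Z_n$ bounds an invariant acyclic region. By the Lefschetz theorem this region contains the fixed point $0$, a contradiction.
\end{proof}

\begin{proposition}\label{area}
Every $\Sigma\in\Cl_n$ has $F(\Sigma)\le16$.
\end{proposition}
\begin{proof}
Let $\chi$ be a cut-off function equal to $1$ on $B_{R'}$ and supported in $B_{R'+1}$, with $|\nabla\chi|\le2$. Take $Q$ as above, so large that it contains $\Sigma\cap B_{R'+1}$, and extend its conformal structure invariantly to $M$. Let $\zeta:M\to M/\Z_n=\mathbb C\cup\{\infty\}$ be the quotient map. Denote its branch values by $\zeta_1,\zeta_2$ (monodromy $1$) and $\zeta_3,\zeta_4$ (monodromy $-1$), all finite. Then
\[
\left(\frac{(\zeta-\zeta_1)(\zeta-\zeta_2)}{(\zeta-\zeta_3)(\zeta-\zeta_4)}\right)^{1/n}
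\]
is single-valued on $M$ and has exactly two simple poles.

By Hersch's lemma, we may compose it with a M\"obius transformation to get a conformal map $\Phi$ of degree two from $M$ to the unit sphere with $\int\chi\Phi w=0$. Its Dirichlet energy is $16\pi$. Applying (B) to the components of $\chi\Phi$ gives
\[
\int\chi^2w\le4\int\big(\chi^2|\nabla\Phi|^2+|\nabla\chi|^2\big)w\le64\pi+4\int|\nabla\chi|^2w .
\]
Now let $R'\to\infty$.
\end{proof}

\begin{lemma}\label{two}
A surface $\Sigma\in\Cl_n$ has positive genus in at most two of any family of disjoint $\Z_n$-invariant open sets.
\end{lemma}
\begin{proof}
Consider a compact invariant subsurface of $\Sigma$, viewed in $M$, and a component of its image in the sphere $M/\Z_n$. Group the four branch values according to the complementary disc containing them; a branch value in the component itself forms its own group. If there are at most two groups, then the preimage of the component embeds in a cover of the sphere with at most two branch values, and so is planar. At most two disjoint connected subsurfaces of a sphere can split four points into three or more groups, because a tree with four leaves has at most two branching vertices.
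\end{proof}

\section{The limit configuration}

From now on we consider surfaces $\Sigma_n\in\Cl_n$ along a sequence $n\to\infty$, and we pass to subsequences freely.

\begin{proposition}\label{limit}
The surfaces $\Sigma_n$ converge with multiplicity one to
\[
\Sigma_\infty=\Pl\cup\Sp(2)\qquad\text{or}\qquad\Sigma_\infty=\Pl\cup\{r=\sqrt2\},
\]
smoothly away from the circle of intersection $\cc$. In a fixed small solid torus $T$ about $\cc$,
\begin{equation}\label{tot}
\int_{\Sigma_n\cap T}|A|^2=8\pi n+O(1).
\end{equation}
\end{proposition}
\begin{proof}
By Proposition \ref{area} and (A), the surfaces converge to a varifold $V$ that is stationary for $F$ and has quadratic area bounds. It is invariant under all rotations about the axis and under reflection in $\Pl$, and its support contains $\Pl$.

We make two observations. First, $\Pl$ is unstable, and points have zero capacity. So the annulus $\mathcal A=\{a\le r\le1/a\}\subset\Pl$ is unstable for all small $a$. It follows that
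\begin{equation}\label{sheets}
\text{$\Sigma_n$ cannot contain two disjoint graphs over $\mathcal A$ tending smoothly to $0$.}
\end{equation}
Otherwise their normalized difference would converge, by Harnack's inequality, to a positive Jacobi field. Second, varying by vertical translation shows that
\begin{equation}\label{half}
\int zw=0\quad\text{for every stationary varifold with quadratic area growth.}
\end{equation}

Passing to a diagonal subsequence, we may assume the following for each set in a countable basis of rotationally invariant open sets: the genus of $\Sigma_n$ in it is either eventually zero or eventually positive. Call an orbit of the rotation group \emph{exceptional} if the genus is eventually positive in each of its neighborhoods. By Lemma \ref{two}, there are at most two exceptional orbits. By (D), away from them $V$ is a smooth embedded surface of revolution, with multiplicities. The remaining set of non-smooth convergence is discrete and rotationally invariant, so it lies on the axis.

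\emph{Step 1: There is an exceptional circle.} If not, $V$ is smooth and embedded away from at most two points. By \eqref{sheets}, $\Pl$ has multiplicity one. The parts of $V$ in $\{z>0\}$ and in $\{z<0\}$ are separately stationary, since points are removable, so they vanish by \eqref{half}. Hence $F(\Sigma_n)\to1$, contradicting (E).

\emph{Step 2: The structure near an exceptional circle $\cc$.} Profiles of rotationally invariant self-shrinkers are geodesics for the metric $r^2w^2(dr^2+dz^2)$. Let $T$ be obtained by rotating a small geodesic disc centered at $\cc$. Since $V$ has finite mass, we may take the disc so small that the profile of $V$ in it consists of finitely many radii.

The components of $\Sigma_n\cap\partial T$ are then small graphs over horizontal circles. By Lemma \ref{RH}, each component of $\Sigma_n\cap T$ is either an annulus or has genus $n-1$ and four boundary circles. Exactly one component, $Q_n$, is of the second kind, and it carries all the genus. Hence $\cc$ is the only exceptional orbit, $\cc\subset\Pl$, and $\rho Q_n=Q_n$.

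We claim that there are no annuli. By (D) and the symmetry, a sequence of annular components $P_n$ would converge smoothly to the surface generated by a diameter of the disc. If the diameter were not horizontal, $P_n$ would meet a ray of $L_n$. It would then contain the whole segment of that ray in $T$, which is impossible. So $P_n$ is a graph over $\Pl\cap T$.

If $\rho P_n=P_n$, then $\rho$ exchanges the two components of $T\setminus P_n$, contradicting $\rho Q_n=Q_n$. If $\rho P_n\ne P_n$, we continue both annuli along the sheets of $\Sigma_n$ outside $T$ and contradict \eqref{sheets}. This proves the claim.

So $\Sigma_n\cap T=Q_n$ has Euler characteristic $-2n$. The Gauss--Bonnet formula gives \eqref{tot}, since $H$, the area and the boundary curvature are bounded.

\emph{Step 3: The limit.} Counted with multiplicity, the profile has four radii at $\cc$, and their unit tangents sum to zero. Each of the two horizontal radii has odd multiplicity. Indeed, $\rho$ reverses the order of the sheets over it and preserves the sheet containing the rays. Together with the reflection symmetry, this forces the horizontal multiplicities to be one and the other two radii to be vertical.

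The vertical radii join smoothly at $\cc$. Continuing them along $V$, we get a self-shrinker of revolution whose profile crosses $\Pl$ exactly once. It has genus zero, so by (C) it is the sphere or the cylinder. Any other component of $V$ would be disjoint from $\Pl$, contradicting \eqref{half}. Allard's theorem gives smooth convergence away from $\cc$.
\end{proof}

We write $R_*\in\{2,\sqrt2\}$ for the radius of $\cc$, and speak of the spherical and the cylindrical case. The upper half of the sphere or cylinder is the radial graph of a function $u_\infty(\vp)$.

\section{The Scherk tower and its wings}

\begin{proposition}\label{core}
After reflecting $\Sigma_n$ in $\Pl$ if necessary, there are $R_n\to R_*$ such that in the coordinates
\[
(\xi,\eta,t)=n\big(\log(|X|/R_n),\ \vp,\ \theta\big)
\]
the surfaces $\Sigma_n$ converge locally smoothly to $\Sch$, with multiplicity one.
\end{proposition}
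\begin{proof}
Let $\lambda_n$ be the maximum of $|A|$ on $\Sigma_n\cap T$, attained at $p_n$. By \eqref{tot}, $\lambda_n\to\infty$, and so $p_n$ approaches $\cc$. The surfaces $\lambda_n(\Sigma_n-p_n)$ converge smoothly to a complete non-flat embedded minimal surface $S$. Since $\Sigma_\infty$ has density $2$ along $\cc$, monotonicity shows that the limit has density at most $2$ at infinity. Hence $S$ is connected and has multiplicity one.

If $\lambda_n/n\to0$, then $S$ is invariant under a line of translations and so is flat, a contradiction.

Suppose that $\lambda_n/n\to\infty$. The images of $p_n$ under $\Z_n$ move apart on the scale $1/\lambda_n$, so \eqref{tot} gives $\int_S|A|^2\le8\pi$. By (G), $S$ is a catenoid. It contains no line, so $\lambda_n\operatorname{dist}(p_n,L_n)\to\infty$. Using the half-turns as well, we now find $2n$ disjoint copies of each compact piece of $S$. This gives $\int_S|A|^2\le4\pi$, a contradiction.

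So $\lambda_n$ is comparable to $n$, and $S$ is periodic. By (F) it is a Scherk surface. One period of a Scherk surface has $\int|A|^2=8\pi$. Thus \eqref{tot} shows that the generator of $\Z_n$ induces a translation by exactly one period. It also shows that $p_n$ is within $O(1/n)$ of $\Pl$, since otherwise $\rho$ would produce a second tower.

In the stated coordinates, with $R_n=|p_n|$, the limit therefore contains the lines $\{\eta=0,\ t\in\pi\Z\}$. One asymptotic plane is then horizontal. The other is invariant under the half-turns, so it is vertical. Hence the limit is $\{\sinh(\xi-\xi_0)\sinh\eta=\pm\sin t\}$. We remove $\xi_0$ by adjusting $R_n$, and the sign by reflecting.
\end{proof}

We call $\Sigma_n$ \emph{normalized} when this reflection has been made.

\begin{lemma}\label{wings}
Given $\ep>0$ and $\vp_0\in[\pi/4,\pi/2)$, there is $K$ such that for large $n$ the surface $\Sigma_n$ contains:
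\begin{itemize}
\item[(1)] two \emph{horizontal wings}, forming the graph of a function $h$ over $\{|\log(r/R_n)|\ge K/n\}\subset\Pl$, with
\[
|\nabla h|+n^{-1}|\nabla^2h|\le\ep,\qquad \sup_{r\ge3}\big(|\nabla h|+r|\nabla^2h|\big)\to0;
\]
\item[(2)] an \emph{upper wing}, the radial graph of a function $u$ over $\{K/n\le\vp\le\vp_0\}$, with $|\nabla(u-u_\infty)|+n^{-1}|\nabla^2u|\le\ep$, and its image under $\rho$.
\end{itemize}
The wings and the \emph{core} $\Sigma_n\cap\{|\xi|,|\eta|\le K+1\}$ cover $\Sigma_n\cap\{|\vp|\le\pi/4\}$. In the spherical case $u$ extends over the pole, and these pieces then cover all of $\Sigma_n$. The function $h$ is odd in $\theta$, and $h/r$ converges smoothly to a function of $\theta$ as $r\to\infty$.
\end{lemma}
\begin{proof}
On compact sets away from $\cc$ we use Proposition \ref{limit}. It remains to treat the intermediate scales and the neighborhood of infinity.

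Rescale by $1/d_n$ about a point of the circle $\{r=R_n,\ z=0\}$, where $d_n\to0$ and $nd_n\to\infty$. By monotonicity, the density ratios of the limit are at least $2$ by Proposition \ref{core}, and at most $2$ by Proposition \ref{limit}. So the limit is a cone. It is translation invariant, and hence consists of four balanced half-planes. It contains $\Pl$ and is symmetric about it, so it is either a pair of orthogonal planes or $\Pl$ with multiplicity two.

The first alternative holds when $nd_n\to\infty$ slowly enough. The rescalings depend continuously on the scale, so it always holds. Allard's theorem now gives four graphs with the stated bounds at all intermediate scales.

Next consider the flows $\sqrt{-\tau}\,\Sigma_n$ for $-1/25\le\tau<0$. Let $X_0$ be a unit vector with $|\vp|\le\pi/4$, or any unit vector in the spherical case. In $B_{1/4}(X_0)$ the limit flow is the static plane $\Pl$ with multiplicity one, or is empty. By (E), the convergence near $X_0$ is smooth, uniformly up to $\tau=0$. Scaling back gives the assertions at infinity.

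Finally, $h$ is odd because of the symmetry $\rho$.
\end{proof}

We let $s=|\log(r/R_n)|$ on the horizontal wings, $s=|\vp|$ on the other two wings, and $s=0$ on the rest of the core. In the next proposition $K$ is large, the constants may depend on $\vp_0$, and $k=0,1,2$.

\begin{proposition}\label{decay}
We have
\begin{equation}\label{hdec}
\begin{aligned}
|\nabla^kh|&\le Cn^{k-1}e^{-cns}&&\text{for }\tfrac12\le r\le4,\\
|\nabla^kh|&\le Ce^{-cn}&&\text{for }r\le\tfrac12,\\
|h|&\le Ce^{-cn}r&&\text{for }r\ge3.
\end{aligned}
\end{equation}
Moreover, there is a solution $U=U_n(\vp)$ of \eqref{rad}, independent of $\vp_0$ and converging smoothly to $u_\infty$ on $[0,\vp_0]$, such that
\begin{equation}\label{udec}
|\nabla^k(u-U)|\le Cn^{k-1}e^{-cn\vp}\quad\text{for }K/n\le\vp\le\vp_0,
\end{equation}
and $U(0)=\log R_n+o(1/n)$.
\end{proposition}
\begin{proof}
The function $h$ has mean zero on circles and vanishes on $L_n$, so $|h|\le Cr/n$. Regard \eqref{vert} as a linear equation for $h$, and apply Lemma B in the coordinates $(n\log r,n\theta)$ on each wing, for $\frac14\le r\le5$. Together with interior estimates, this gives the first line of \eqref{hdec}. The maximum principle on a small disc gives the second. For $r\ge3$, both $r-2/r$ and $r^2$ are positive strict supersolutions of the same linear equation. Since $h=O(r)$, comparison with $Ce^{-cn}(r-2/r)+\delta r^2$, $\delta\downarrow0$, gives the third.

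The function $u_\theta$ is bounded, has mean zero on circles, and solves the linearization of \eqref{rad}. We apply Lemma B in the coordinates $(n\vp,n\theta)$, on a slightly longer interval, followed by interior estimates. This gives $|\nabla^ku_\theta|\le Cn^ke^{-cn\vp}$. If $\bar u(\vp)$ is the mean of $u$ over $\theta$, it follows that
\[
|\nabla^k(u-\bar u)|\le Cn^{k-1}e^{-cn\vp},\qquad\text{and hence}\qquad|\mathcal R(\bar u)|\le Cne^{-cn\vp}.
\]
Let $U$ solve the ODE $\mathcal R(U)=0$ with the same Cauchy data as $\bar u$ at $\vp=\pi/4$. These data converge to those of $u_\infty$, so $U\to u_\infty$. Gronwall's inequality gives $|\bar u-U|+|\bar u'-U'|\le Ce^{-cn\vp}$. One further integration, and the equation itself, give \eqref{udec}.

Finally, evaluate \eqref{udec} at $\vp=\Lambda/n$. By Proposition \ref{core} and $u_\infty'(0)=0$, we get $\limsup n|U(0)-\log R_n|\le Ce^{-c\Lambda}$ for every large $\Lambda$.
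\end{proof}

\section{Balancing and the exclusion of the cylinder}

Let $\mathcal U_n$ be the radial graph of $U$ over $\{0\le\vp\le\pi/4\}$. It is an exact self-shrinker with boundary. It meets $\Pl$ in the circle of radius $\hat R=e^{U(0)}$, where its outward conormal is
\[
\mu=-\sin\beta\,e_r-\cos\beta\,e_z,\qquad\tan\beta=U'(0).
\]
We compare the two surfaces
\[
\Omega_n=\Sigma_n\cap\{|\vp|\le\pi/4,\ r\le3\},\qquad\Omega_n^0=(\Pl\cap\{r\le3\})\cup\mathcal U_n\cup\rho\,\mathcal U_n .
\]

\begin{lemma}\label{deficit}
If $G$ is a smooth function of $|X|^2$, with value $G_*$ on $\cc$, then
\[
\int_{\Omega_n}G-\int_{\Omega^0_n}G=-\frac{4\pi\log2}{n}\,R_*^2G_*+o(1/n).
\]
\end{lemma}
\begin{proof}
Fix a large $\Lambda$, and cut all four wings at $s=\Lambda/n$. By Proposition \ref{decay}, the outer parts contribute $O(e^{-c\Lambda}/n)$ to the difference. The inner part of $\Omega_n$ consists of $n$ congruent pieces. After scaling by $n/R_n$, each converges to one period of $\Sch\cap\{|\xi|,|\eta|\le\Lambda\}$. The corresponding pieces of $\Omega_n^0$ converge to one period of the asymptotic planes. Now use Lemma A(1), and let $\Lambda\to\infty$.
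\end{proof}

\begin{proposition}[Balancing]\label{bal}
\[
\sin\beta=-\frac{(4-R_*^2)\log2}{2n}+o(1/n).
\]
\end{proposition}
\begin{proof}
By \eqref{dil}, every compact piece $\Omega$ of a self-shrinker satisfies
\begin{equation}\label{flux}
\int_\Omega(4-|X|^2)w=2\int_{\partial\Omega}(X\cdot\mu)\,w .
\end{equation}
Apply this to $\Omega_n$ and to the three pieces of $\Omega_n^0$, and subtract. The terms on $\{r=3\}$ and on $\{|\vp|=\pi/4\}$ cancel up to $O(e^{-cn})$. What remains comes from the two copies of the circle of radius $\hat R$:
\[
\int_{\Omega_n}(4-|X|^2)w-\int_{\Omega_n^0}(4-|X|^2)w=8\pi\hat R^2e^{-\hat R^2/4}\sin\beta+O(e^{-cn}).
\]
Compare this with Lemma \ref{deficit}.
\end{proof}

\begin{theorem}\label{nocyl}
The cylindrical case does not occur.
\end{theorem}
\begin{proof}
Suppose that $R_*=\sqrt2$. Then $\sin\beta\le-c/n$ by Proposition \ref{bal}.

Let $W_n$ be the disjoint union of $\mathcal U_n$ and $\Sigma_n\cap\{\vp\ge\pi/4\}$. We know nothing about the shape of the second piece far from the origin. However, it has quadratic area growth, and by Lemma \ref{wings} its boundary is a single circle. Put $p=r^2-2$ and $q=z^2-2$. By \eqref{quad},
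\[
q\,\Delta_wp-p\,\Delta_wq=2\nu_z^2(|X|^2-4).
\]
Integrate this against $w$ over $W_n$. The two boundary terms at $\vp=\pi/4$ cancel up to $O(e^{-cn})$. On the circle in $\Pl$ we have $q=-2$, $\partial_\mu q=0$ and $\partial_\mu p=-2\hat R\sin\beta$. Therefore
\begin{equation}\label{poh}
\int_{W_n}\nu_z^2\,(|X|^2-4)\,w=4\pi\hat R^2e^{-\hat R^2/4}\sin\beta+O(e^{-cn})\le-\frac cn .
\end{equation}

Let $m_n^2=\int_{W_n\cap B_3}\nu_z^2w$. The integrand in \eqref{poh} is non-negative outside $B_2$. Hence $m_n^2\ge c/n$, and
\begin{equation}\label{poh2}
\int_{W_n\cap B_R}\nu_z^2\,(|X|^2-4)\,w\le0\qquad\text{for every }R\ge3 .
\end{equation}

On each fixed ball, \eqref{udec} allows us to replace $W_n$ by the radial graph of $U$. This changes $\nu_z$ by $O(e^{-cn})=o(m_n)$. On that graph $\nu_z/m_n$ is rotationally invariant and solves \eqref{nuz}, which is a linear ODE whose coefficients converge to those for the cylinder. Its weighted $L^2$ norm over $B_3$ tends to $1$. So it subconverges, locally uniformly on $[0,\infty)$, to a solution $\psi\not\equiv0$ of
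\[
\psi''-\tfrac12z\psi'+\tfrac12\psi=0 .
\]
On the cylinder $|X|^2-4=z^2-2$, so \eqref{poh2} gives
\[
\int_0^\infty\psi^2(z^2-2)e^{-z^2/4}\,dz\le0 .
\]
One solution of the ODE is $z$, and every solution independent of it grows like $z^{-2}e^{z^2/4}$. Hence $\psi$ is a non-zero multiple of $z$. But $\int_0^\infty z^2(z^2-2)e^{-z^2/4}dz=8\sqrt\pi>0$, a contradiction.
\end{proof}

\begin{proposition}\label{position}
We have $R_n=2+o(1/n)$. Moreover, $U-\log2$ is $o(1/n)$ in $C^2([0,\pi/4])$, and $u-\log2$ is $o(1/n)$ in $C^2(\{\vp\ge\pi/4\})$.
\end{proposition}
\begin{proof}
Now $R_*=2$, so Proposition \ref{bal} gives $U'(0)=o(1/n)$. Let $\ep_n=|U(0)-\log2|+|U'(0)|$, and suppose that $\ep_n\ge c/n$ along a subsequence.

Then $(U-\log2)/\ep_n$ subconverges on $[0,\pi/2)$ to a rotationally invariant solution $v\not\equiv0$ of $\Delta v+4v=0$ with $v'(0)=0$. By \eqref{udec}, $(u-\log2)/\ep_n$ has the same limit on $\{0<\vp<\pi/2\}$. The function $u-\log 2$ solves a linear elliptic equation with bounded coefficients near the pole. The maximum principle on a fixed small cap therefore shows that $v$ is bounded, and hence smooth at the pole. This contradicts Lemma \ref{neu}.

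So $\ep_n=o(1/n)$. The assertions follow from the ODE, Proposition \ref{decay}, the same maximum principle, and interior estimates.
\end{proof}

From now on we take $R_n=2$. This does not affect Proposition \ref{core}.

\begin{corollary}\label{entropy}
$F(\Sigma_n)=1+\dfrac4e-\dfrac{4\log2}{e\,n}+o(1/n)$.
\end{corollary}
\begin{proof}
Apply Lemma \ref{deficit} with $G=w/4\pi$. By Proposition \ref{position}, replacing $\mathcal U_n$ and the two polar caps by the corresponding parts of $\Sp(2)$ changes $F$ by $o(1/n)$. For $r\ge3$, interpolation between \eqref{hdec} and Lemma \ref{wings} gives $|\nabla h|\le Ce^{-cn}$. So this part may be replaced by the plane. Finally, $F(\Pl)=1$ and $F(\Sp(2))=4/e$.
\end{proof}

\section{The exterior problem}

Let $\sigma=\sigma_{n-1}$, and let $\fa(r)$ be the function of Lemma C. Then $r\fa(r)\sin n\theta$ solves the linearization $\mathcal L_0=\Delta-\frac12X\cdot\nabla+\frac12$ of \eqref{vert}. We show that it describes the outer wing all the way from the core to infinity.

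\begin{proposition}\label{cone}
For each $\delta\in(0,\frac12)$ there is $K$ such that, for large $n$,
\[
|h-\sigma r\fa(r)\sin n\theta|\le2\delta\,\sigma r\fa(r)\,|\sin n\theta|\qquad\text{for }r\ge r_K:=2e^{K/n}.
\]
\end{proposition}
\begin{proof}
By symmetry it suffices to work in the sector $0\le\theta\le\pi/n$. On the arc $r=r_K$, Propositions \ref{core} and \ref{position} show that $nh/r$ converges in $C^1$ to $\operatorname{arsinh}(\sin t/\sinh K)$. Both functions vanish at $t=0$ and $t=\pi$. By Lemma C, $n\sigma\fa(r_K)\to2e^{-K}$. Therefore
\begin{equation}\label{arc}
h=\big(1+O(e^{-2K})+o(1)\big)\,\sigma r\fa(r)\sin n\theta\qquad\text{on }r=r_K .
\end{equation}

Let $B_\pm=(1\pm\delta)\sigma\fa$. Since $\fa$ decreases, $nB_\pm\le4e^{-K}$ for $r\ge r_K$. With a constant $\kappa$ to be chosen, define
\[
b_\pm=r\big(B_\pm\mp\kappa n^2B_\pm^3\big)\sin n\theta .
\]
Writing $B=B_\pm$, the ODE in Lemma C gives
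\[
\mathcal L_0(rB^3\sin n\theta)=\Big(\frac{2(n^2-1)B^3}{r}+6rB(B')^2\Big)\sin n\theta .
\]
In polar coordinates, every term of $\nabla^2b_\pm(\nabla b_\pm,\nabla b_\pm)$ contains a factor $\sin n\theta$. As long as $\kappa n^2B^2\le1$, the derivative bounds in Lemma C therefore give
\[
|\mathcal Q(b_\pm)-\mathcal L_0b_\pm|\le C_0\,n^4B^3r^{-1}\sin n\theta,
\]
with an absolute constant $C_0$. Take $\kappa=C_0$, and then take $K$ so large that $\kappa n^2B_\pm^2\le\delta/4$. Then $\mathcal Q(b_+)\le0\le\mathcal Q(b_-)$. If $K$ is large enough, \eqref{arc} also gives $b_-\le h\le b_+$ on the boundary of the region.

We can write $\mathcal Q(b_\pm)-\mathcal Q(h)=\mathcal L(b_\pm-h)$, where
\[
\mathcal L=a^{ij}(\nabla h)\partial_{ij}+E\cdot\nabla-\tfrac12X\cdot\nabla+\tfrac12,\qquad|E|\le C|\nabla^2b_\pm|\le Ce^{-K}n/r .
\]
The function $\Phi=r^2\cos(n\theta/2-\pi/4)$ is at least $r^2/\sqrt2$ in the sector. With $\ep$ as in Lemma \ref{wings}, it satisfies
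\[
\mathcal L\Phi\le\frac{4-n^2/4}{\sqrt2}+C(\ep+e^{-K})n^2,
\]
which is negative for large $K$ and $n$. Since $b_\pm-h=O(r)$, the maximum principle applied to $(b_\pm-h)/\Phi$ gives $b_-\le h\le b_+$ everywhere.
\end{proof}

\begin{corollary}\label{haus}
For $R\ge3$ and large $n$, the Hausdorff distance between $\Sigma_n\cap B_R$ and $\Sigma_\infty\cap B_R$ lies between $c(1/n+\sigma R)$ and $C(1/n+\sigma R)$.
\end{corollary}
\begin{proof}
In $B_3$ the distance is $O(1/n)$, by Propositions \ref{core}, \ref{decay} and \ref{position}. For $3\le r\le2n$, \eqref{hdec} gives $|h|\le C/n$. For $r\ge2n$, Proposition \ref{cone} and Lemma C give $|h|\le C\sigma r$. This proves the upper bound.

For the lower bound, note that $(0,0,\pi/2)\notin\Sch$. So the point of $\cc$ with $\theta=\pi/2n$ is at distance at least $c/n$ from $\Sigma_n$. Also, since $\fa\ge1$, the point of $\Sigma_n$ over $(r,\theta)=(0.9R,\pi/2n)$ is at distance at least $c\sigma R$ from $\Sigma_\infty$.
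\end{proof}

\section{The linearized problem: Uniqueness of the self-shrinkers}

\begin{theorem}\label{unique}
For large $n$, any two members of $\Cl_n$ are equal or are mirror images in $\Pl$.
\end{theorem}
\begin{proof}
Otherwise there are two normalized sequences $\Sigma_n\ne\tilde\Sigma_n$ to which all the preceding results apply. Objects on the second surface will carry a tilde.

Fix a large $K$. Choose a $\Z_n$-invariant unit vector field $N$ along $\Sigma_n$ that is uniformly transverse to it. Outside the core we take $N$ vertical on the horizontal wings and radial on the other two. In the core we interpolate, in such a way that $N$ converges smoothly in the coordinates $(\xi,\eta,t)$. By Propositions \ref{core}, \ref{decay} and \ref{position},
\[
\tilde\Sigma_n=\{X+f(X)N(X):X\in\Sigma_n\},\qquad m:=\sup_{r\le4}|f|=o(1/n).
\]
We have $m>0$ by analyticity, and $f=0$ on $L_n$. As a difference of two solutions, $f$ solves a linear elliptic equation whose coefficients are bounded on the scale $1/n$. Hence $|\nabla^kf|\le Cn^km$ for $r\le7/2$ and $k\le2$.

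\emph{Step 1: The horizontal wings.} Here $f=\pm(\tilde h-h)$ has mean zero on circles. As in Proposition \ref{decay}, Lemma B and the maximum principle near the origin give
\begin{equation}\label{fh}
|f|+n^{-1}|\nabla f|\le Cm\,(e^{-cns}+e^{-cn})\qquad\text{for }r\le3 .
\end{equation}
For $r\ge3$, the linear equation for $f$ has the form of \eqref{vert} with an extra first-order coefficient of size $o(1)/r$. So $r^2$ is still a strict supersolution. Since $f=O(r)$, we get $|f|\le Cme^{-cn}r^2$ there.

\emph{Step 2: The upper wing.} Put $v=\tilde u-u$. It satisfies $\mathcal Lv=0$, where $\mathcal L=\int_0^1D\mathcal R[u+\tau v]\,d\tau$. Define $\mathcal L^0$ in the same way from $U$ and $\tilde U$. Its coefficients are independent of $\theta$, and they converge to those of $\Delta+4$.

By \eqref{udec}, the second-order coefficients of $\mathcal L-\mathcal L^0$ are $O(e^{-cn\vp})$, and the others are $O(ne^{-cn\vp})$. Hence
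\[
|\mathcal L^0v|\le Cn^2m\,e^{-cn\vp}.
\]
The same bound holds for the $\theta$-mean $\bar v$ and for $v-\bar v$. We apply Lemma B and interior estimates to $v-\bar v$. We compare $\bar v$, by Gronwall's inequality, with the solution $v_0(\vp)$ of $\mathcal L^0v_0=0$ having the same Cauchy data at $\pi/4$. The result is
\begin{equation}\label{fv}
|v-v_0|+n^{-1}|\nabla(v-v_0)|\le Cm\,e^{-cn\vp}\qquad\text{for }\vp\le\pi/4 .
\end{equation}

Away from the equator, interior estimates hold on the unit scale. So $v/m$ subconverges smoothly on the open hemisphere, and $v_0/m$ subconverges in $C^1([0,\pi/4])$. By \eqref{fv} and unique continuation, the common limit is a rotationally invariant solution $v_\infty$ of $\Delta v_\infty+4v_\infty=0$ on the closed hemisphere.

\emph{Step 3: The boundary condition.} Let $\Omega=\Sigma_n\cap\{r\le3\}$ and $\tilde\Omega=\tilde\Sigma_n\cap\{r\le3\}$, and put $G=(4-|X|^2)w$. By \eqref{flux} and \eqref{fh},
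\[
\int_{\tilde\Omega}G-\int_\Omega G=O(me^{-cn}).
\]
We now expand the left side in $Y=fN$. The estimates above give $|Y|+|\nabla Y|\le Cm(1+ne^{-cns})$, which tends to zero. So the quadratic remainder is bounded by
\[
C\int_\Omega\big(|Y|^2+|\nabla Y|^2\big)\le Cnm^2=o(m).
\]
Up to a boundary term of size $O(me^{-cn})$, the linear term is
\[
\int_\Omega(\partial_\nu G+HG)\,Y\cdot\nu=-2\int_\Omega(X\cdot\nu)(Y\cdot\nu)\,w .
\]

Divide by $m$ and use bounded convergence. The core and the horizontal wings contribute nothing in the limit. The upper and lower wings contribute equally, because both surfaces are invariant under $\rho$. Thus the integral of $v_\infty$ over the hemisphere vanishes. Integrating $\Delta v_\infty+4v_\infty=0$ then gives $v_\infty'(0)=0$, and so $v_\infty=0$ by Lemma \ref{neu}.

\emph{Step 4: The core.} We now know that
\[
|f|\le m\big(Ce^{-cns}+o(1)\big)\qquad\text{on }\Sigma_n\cap\{r\le4\}.
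\]
So the supremum $m$ is attained where $ns$ is bounded. Hence $(N\cdot\nu)f/m$ subconverges to a non-zero periodic Jacobi field on $\Sch$. This field tends to zero along all four wings and vanishes on the horizontal lines, contradicting Lemma A(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $n=g+1$. For large $g$, \cite[Theorem 1.1]{KKM} provides a $G_n$-invariant self-shrinker of genus $g$. By Lemma \ref{sym}, every such surface lies in $\Cl_n$. So (i) and (ii) follow from Theorem \ref{unique}.

Part (iii) follows from Lemma \ref{wings} and Proposition \ref{cone}, on letting $r\to\infty$ and then $\delta\to0$. Parts (iv) and (v) are Corollaries \ref{haus} and \ref{entropy}. These results were proved along a subsequence of an arbitrary sequence, with constants determined by the fixed limits $\Sigma_\infty$ and $\Sch$. They therefore hold for all large $g$.
\end{proof}

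\section*{Appendix A: Scherk's tower}

\begin{lemA}
\begin{itemize}
\item[(1)] One period of $\Sch\cap\{|\xi|,|\eta|\le\Lambda\}$ has area $8\pi\Lambda-4\pi\log2+o(1)$ as $\Lambda\to\infty$. The corresponding part of the asymptotic planes has area $8\pi\Lambda$.
\item[(2)] A $2\pi$-periodic Jacobi field on $\Sch$ that tends to zero along all four wings and vanishes on the line $\{\eta=t=0\}$ is zero.
\end{itemize}
\end{lemA}
\begin{proof}
(1) Take the period $\pi/2\le t\le5\pi/2$, which is bounded by planes of symmetry. The coordinates are harmonic, and $|\nabla\xi|^2+|\nabla\eta|^2+|\nabla t|^2=2$. By Green's formula, each of $\int|\nabla\xi|^2$ and $\int|\nabla\eta|^2$ equals $4\pi\Lambda+o(1)$. Similarly $\int|\nabla t|^2=2\pi\ell+o(1)$, where $\ell$ is the length of the curve $\sinh\xi\sinh\eta=1$ in the square. Arc length on each of its two branches is $|\coth\xi|\,d\xi$. So $\ell=4\log\sinh\Lambda=4\Lambda-4\log2+o(1)$, and (1) follows.

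(2) The Gauss map identifies $\Sch/2\pi\Z$ conformally with the unit sphere minus the points $\pm e_\xi,\pm e_\eta$. It turns the Jacobi equation into $(\Delta+2)v=0$. A bounded solution extends over the punctures, so it is a linear function of $\nu$. If it vanishes at the punctures, it is a multiple of $\nu\cdot e_t=\pm\cos t/(\cosh\xi\cosh\eta)$. This function is non-zero on the line.
\end{proof}

\section*{Appendix B: Decay on long cylinders}

\begin{lemB}
For each $\Lambda\ge1$ there are $\ep,\kappa_0,C>0$ with the following property. Let $v$ be a function on $[y_0,y_1]\times\R/2\pi\Z$ with mean zero on each circle and $|v|\le1$. Suppose that
\[
|a^{ij}v_{ij}+b^iv_i+b^0v|\le e^{-\kappa(y-y_0)},
\]
where $0<\kappa\le\kappa_0$, $(a^{ij})\ge\Lambda^{-1}$, $\|a^{ij}\|_{C^1}\le\Lambda$, and $|b^i|,|b^0|\le\ep$. Then
\[
|v|\le C\big(e^{-\kappa(y-y_0)}+e^{-\kappa(y_1-y)}\big).
\]
\end{lemB}
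\begin{proof}
Let $E=a^{ij}v_{ij}+b^iv_i+b^0v$, and let $m(y)$ be the maximum of $|v|$ on the circle at $y$. We claim that, for some large $\ell$ and small $\ep$ depending only on $\Lambda$,
\[
m(y)\le\tfrac14\max_{|y'-y|\le\ell}m(y')+\ell\max_{|y'-y|\le\ell}|E|
\]
whenever $[y-\ell,y+\ell]\subset[y_0,y_1]$. If not, normalize $m(y)=1$ and let $\ell\to\infty$ and $\ep\to0$. In the limit we get a bounded non-zero solution of $a^{ij}v_{ij}=0$ on the whole cylinder. By Harnack's inequality it is constant. It has mean zero, so it vanishes, a contradiction.

Define $\kappa_0$ by $e^{\kappa_0\ell}=2$. Let $J$ be the maximum of $m(y)/(e^{-\kappa(y-y_0)}+e^{-\kappa(y_1-y)})$. If it is attained within $\ell$ of an endpoint, then $J\le2$. Otherwise the claim gives $J\le J/2+2\ell$.
\end{proof}

\section*{Appendix C: The exterior mode}

\begin{lemC}
Let $\alpha=(n-1)/2$ and
\[
\fa(r)=\frac1{\Gamma(\alpha)}\int_0^\infty e^{-\tau}\tau^{\alpha-1}\Big(1+\frac{4\tau}{r^2}\Big)^{\alpha+1}d\tau .
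\]
Then $\fa$ decreases to $1$ and solves
\[
\fa''+\Big(\frac3r-\frac r2\Big)\fa'=\frac{n^2-1}{r^2}\,\fa .
\]
It satisfies $r|\fa'|\le(n+1)\fa$ and $r^2|\fa''|\le(n+1)(n+2)\fa$, and $\fa\le2$ for $r\ge2n$. For fixed $K$, we have $n\sigma_{n-1}\fa(2e^{K/n})\to2e^{-K}$ as $n\to\infty$.
\end{lemC}
\begin{proof}
Put $x=r^2/4$. Then $x^{-\alpha}\fa$ is the standard integral representation of Tricomi's solution of Kummer's equation $xy''+(n+1-x)y'-\alpha y=0$. This is equivalent to the stated ODE. The derivative bounds follow by differentiating under the integral. The inequality $1+\tau/x\le e^{\tau/x}$ gives $\fa\le(1-(\alpha+1)/x)^{-\alpha}\le2$ for $r\ge2n$.

Substituting $y=\tau+x$, we find
\[
\fa=\frac{x^{-\alpha-1}e^{x}}{\Gamma(\alpha)}\int_x^\infty e^{-y}y^{n-1}\Big(1-\frac xy\Big)^{\alpha-1}dy .
\]
Take $x=e^{2K/n}$, so that $x\to1$ and $x^{-\alpha-1}\to e^{-K}$. The probability measure $e^{-y}y^{n-1}dy/\Gamma(n)$ concentrates where $y/n\to1$. The last factor of the integrand lies in $[0,1]$ and tends to $e^{-1/2}$ there. Hence $\fa\sim e^{-K}\sqrt e\,\Gamma(n)/\Gamma(\alpha)$. Since $\sigma_{n-1}=2\Gamma(\alpha)/(\sqrt e\,n!)$, the limit follows.
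\end{proof}

\end{document}
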